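\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}

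\title{\bf Multi-dimensional fluctuations\\ of the edges of an optimal matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the optimal matching, for the quadratic cost, between two uniform samples of Poisson size on a flat torus of dimension $d\geq3$. We determine the joint limit law of the sums $\sum_i g(Z_i)$ over its edge vectors $Z_i$, for arbitrary smooth $g$. For $d\geq5$ the limit is a non-degenerate Gaussian field indexed by $g$. For $d=3,4$ all these sums are governed by a single random $d\times d$ matrix, which is Gaussian for $d=4$ and lives in the second Wiener chaos for $d=3$. The proofs rest on an exact change of measure for optimal assignments and on Malliavin calculus on an auxiliary Poisson space.
\end{abstract}
\tableofcontents

\section{Introduction}

Let $d\geq3$, and let $\T=\R^d/L\Z^d$ be the flat torus of volume $n=L^d$. Consider a Poisson measure on $\T\times\T$ with control $n^{-1}dx\,dy$, and call its points $(X_i,Y_i)$, $i\leq N$. Thus $N$ is Poisson with mean $n$ and, given $N$, the $X_i$ and the $Y_i$ form two independent uniform samples. The {\sl optimal matching} is the a.s.\ unique permutation $\pi$ minimizing $\sum_i{\rm dist}(X_i,Y_{\pi(i)})^2$. Its $i$th {\sl edge} is the shortest vector $Z_i\in\R^d$ representing $X_i-Y_{\pi(i)}$.

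Write $\cC^k$ for the class of $C^k$ functions on $\R^d$ whose derivatives of order at most $k$ grow at most polynomially. Our goal is to find, as $n\to\infty$, the joint fluctuations of the {\sl edge statistics}
\begin{equation}\label{S}
S_n(g)=\sum_{i=1}^N g(Z_i),\qquad g\in\cC^2,
\end{equation}
that is, the fluctuations of the empirical distribution of the edges.

When $g(z)=|z|^2$, the sum (\ref{S}) is the {\sl value} of the optimization problem, and duality controls its response to the insertion of a point. For general $g$ it is a statistic of the {\sl optimizer}. Inserting one pair rematches all the points of an alternating path, and optimality says nothing about the resulting change in $S_n(g)$. So the add-one cost, on which the Malliavin--Stein bounds of Peccati and Zheng \cite{PZ} and of Last, Peccati and Schulte \cite{LPS} are built, is not under control. To our knowledge, even the order of $\Var S_n(g)$ was unknown.

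A typical edge converges in law to an isotropic random vector $Z_\infty$. In terms of this vector, our results are as follows.\\

\noindent{\bf (I)} If $d\geq5$, the variables $n^{-1/2}(S_n(g)-\E S_n(g))$ converge jointly, together with their covariances, to a Gaussian family. The limiting variance is positive unless $\nabla g(Z_\infty)=0$ almost surely (Theorem \ref{high}).\\

\noindent{\bf (II)} If $d=3$ or $4$, then $S_n(g)$ is asymptotically an explicit double Wiener--It\^o integral, which depends on $g$ only through the matrix $\E\nabla^2g(Z_\infty)$. The fluctuations are Gaussian of order $\sqrt{n\log n}$ for $d=4$, and non-Gaussian of order $n^{2/3}$ for $d=3$ (Theorem \ref{low}).\\

\noindent{\bf (III)} Both results come from an exact formula of Girsanov type (Theorem \ref{girsanov}), which splits $S_n(g)$ in two. The formula alone shows that the first part is asymptotically Gaussian, so that part is never differentiated. The second part is a differentiable functional of another Poisson measure, and we obtain sharp bounds on its Malliavin derivative.\\

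The closest earlier results concern the optimal value in the one-sample problem. Feng and Mordant \cite{FM} found its limit law for $d\leq4$, and Feng \cite{Feng} proved a CLT for $d\geq5$. For the uniform law on the torus, this answered a question recorded in \cite{dB}. A smoothed version had been treated by Ledoux \cite{Led}, and the underlying linearization goes back to \cite{CLPS}. As for the optimizer, Goldman and Huesmann \cite{GH} proved that large-scale {\sl linear} averages of the one-sample displacement converge to a Gaussian field for $d=2,3$; see also \cite{GMS} for empirical potentials. These results do not reach non-linear functions of individual edges. Our own restrictions are the quadratic cost, the torus, the Poisson sample size and the smoothness of $g$.

Section 2 sets up the auxiliary Poisson space and its Laguerre tessellation. Section 3 contains the change of measure, and Section 4 the bounds on Malliavin derivatives. The limit theorems are proved in Section 5 and illustrated in Section 6. The proofs of some geometric estimates are postponed to an Appendix (Section 7).

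\section{Preliminaries}

Constants $C,c$ may depend on $d$ and on the test functions, but not on $n$, which is assumed large. We set $U=[0,1]^d$. Functions on $\T$ are identified with periodic functions on $\R^d$. We write $\|f\|$ for the norm of $L^2(\T)$, and $\av f=n^{-1}\int_\T f$.

\subsection{Poisson measures and local polynomials}

Let $\eta$ be a Poisson measure on $\R^d\times(0,\infty)$ with control $dx\,e^{-t}dt$. Its points above $[-L/2,L/2)^d$, viewed as marked points of $\T$, are denoted by $(X_i,E_i)$, $i\leq N$. Corollary \ref{dirichlet} will justify the reuse of the letters $X_i$ and $N$. The same $\eta$ serves for every $n$. We put
$$\mu=\sum_iE_i\delta_{X_i},\qquad \bar E=\mu(\T)/n,\qquad \partial_i=\partial/\partial E_i.$$
As in \cite{PZ}, $I_q$ denotes the multiple Wiener--It\^o integral of order $q$, and $D_{x,t}F=F(\eta+\delta_{(x,t)})-F(\eta)$ is the Malliavin derivative.

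\begin{lemma}\label{hardy}
Let $F$ be a square-integrable functional of the points of $\eta$ above a bounded set. Assume that $F$ is $C^1$ in each mark, and that letting a mark tend to $0$ has the same effect as deleting the point. Then, for every Borel set $V$,
$$\E\int_V\!\int_0^\infty(D_{x,t}F)^2e^{-t}dt\,dx\leq4\,\E\sum_{X_i\in V}(\partial_iF)^2,\qquad\text{and}\qquad \Var F\leq4\,\E\sum_i(\partial_iF)^2.$$
\end{lemma}
\begin{proof}
Combine Hardy's inequality $\int(f(t)-f(0))^2e^{-t}dt\leq4\int f'(t)^2e^{-t}dt$ with the Mecke formula, and then use the Poincar\'e inequality on the Poisson space (see \cite{LP}).
\end{proof}

Recall that the contraction $h\star_r^lh$ is obtained by identifying $r$ variables in $h\otimes h$ and integrating out $l$ of them. We shall use the following criterion from \cite[Section 5.3]{PZ}. Its integrability hypotheses (Assumptions A--C there) hold for the kernels considered here, which have bounded spatial support and are bounded by polynomials in the marks.

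\begin{theorem}[Peccati and Zheng]\label{pz}
Consider a sequence of vectors of multiple integrals of fixed orders, with converging covariances. Suppose that each symmetric kernel $h_n$, of order $q$ say, satisfies $\|h_n\|_{L^4}\to0$ and $\|h_n\star_r^lh_n\|_{L^2}\to0$ for $1\leq r\leq q$ and $1\leq l\leq r\wedge(q-1)$. Then the vectors converge in law to a centered Gaussian vector with the limiting covariance.
\end{theorem}

A {\sl local polynomial} is a sequence $\Pi_n=\sum_{q=1}^{q_0}I_q(h_q)$ of integrals over the marked torus. Here $h_q$ is a fixed smooth function of $(x_2-x_1,\ldots,x_q-x_1,t_1,\ldots,t_q)$, with compact support in $\R^{d(q-1)}\times(0,\infty)^q$. The symmetrizations of $n^{-1/2}h_q$ have contractions of norm $O(n^{-1/2})$. Hence $n^{-1/2}\Pi_n$ is asymptotically Gaussian, by Theorem \ref{pz}. Its moments are bounded, since $\Pi_n$ is a sum of finitely dependent terms.

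\begin{lemma}\label{approx}
Let $F_n$ be square-integrable functionals of $(X_i,E_i)_{i\leq N}$, invariant under translations of $\T$. Assume that $DF_n$ converges in $L^2(\p\otimes dx|_U\otimes e^{-t}dt)$. Then for every $\varepsilon>0$ there is a local polynomial such that $\limsup_n n^{-1}\Var(F_n-\Pi_n)\leq\varepsilon$.
\end{lemma}
\begin{proof}
The $q$th chaos kernel of $F_n$ is a function $f_{n,q}$ of the differences $x_j-x_1$ and of the marks. By assumption each $f_{n,q}$ converges in $L^2$, and $\sum_qq\,q!\|f_{n,q}\|_{L^2}^2$ is bounded. Since symmetrization decreases norms,
$$n^{-1}\Var(F_n-\Pi_n)\leq\sum_{q\leq q_0}q!\,\|f_{n,q}-h_q\|_{L^2}^2+C/q_0.$$
Choose $q_0$ large, and then $h_q$ close to $\lim_nf_{n,q}$.
\end{proof}

\subsection{Laguerre tessellations}

Fix distinct points $X_1,\ldots,X_N\in\T$ and weights $u\in\R^N$, taken modulo constants. The lifts $x_\alpha\in\R^d$ of the $X_i$ are called {\sl sites}, and they inherit the weights. Set
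$$\varphi(y)=\max_\alpha\big(u_\alpha-\tfrac12|x_\alpha-y|^2\big).$$
The {\sl cell} $C_\alpha$ is the convex polytope on which $\alpha$ attains the maximum. We write $C_i\subset\T$ for the cell of $X_i$ and $m_i$ for its volume. On $C_\alpha$ we put
$$T(y)=x_\alpha,\qquad Z(y)=x_\alpha-y=\nabla\varphi(y).$$
A {\sl cell function} is a function that is constant on each cell. Periodic cell functions are identified with vectors of $\R^N$.

Let $\Sigma$ be the union of the facets, and $\cH$ the surface measure. On the facet between $C_\alpha$ and $C_\beta$, let $[\phi]$ be the jump of a function $\phi$ from $C_\alpha$ to $C_\beta$. A key property of the quadratic cost is that the unit normal to this facet is $\nu=[T]/|[T]|$. Define a measure and a bilinear form by
$$\Gamma(\phi,\psi)=\frac{[\phi][\psi]}{|[T]|}\,\cH|_\Sigma,\qquad\cE(\phi,\psi)=\Gamma(\phi,\psi)(\T),$$
and abbreviate $\Gamma(\phi)=\Gamma(\phi,\phi)$, $\cE(\phi)=\cE(\phi,\phi)$.

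Let $\cU$ be the set of weights for which all $m_i>0$. The map $u\mapsto m/n$ is a $C^1$ diffeomorphism from $\cU$ onto the open simplex; see \cite{KMT}, and \cite[Section 2]{Feng} for the torus. A variation $\dot u$ of the weights moves each facet at speed $[\dot u]/|[T]|$, and facet areas are continuous on $\cU$. Consequently, if $\gamma(y)=a(T(y),y)$ is periodic, with $a$ fixed and continuous in $y$, then $\int_\T\gamma$ is $C^1$ on $\cU$, and
\begin{equation}\label{variation}
\text{its derivative in the direction $\dot u$ equals }\ \cE(\gamma,\dot u).
\end{equation}

\subsection{The tessellation of $\eta$}

To $\eta$ we attach the tessellation of $\T$ with volumes $m_i=E_i/\bar E$.

\begin{remark}[Convention]\label{convention}
In all asymptotic estimates we restrict expectations to the event that $N/n$ and $\bar E$ belong to $[\frac12,2]$. Its complement has probability $O(e^{-cn})$. Accordingly, Lemmas \ref{hardy} and \ref{approx} are applied to the functionals $H$ of Section 4 after multiplication by a smooth function of $\bar E$, equal to $1$ on $[\frac12,2]$ and supported in $[\frac14,4]$. The resulting functionals and their derivatives are bounded by polynomials in $n$ and $N$ (see Step 1 of the proof of Proposition \ref{main}). The discarded event therefore contributes exponentially small errors.
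\end{remark}

\begin{definition}
Let $C_0$ be a large dimensional constant. A ball $B(x,s)\subset\R^d$ is {\bf regular} if
\begin{enumerate}
\item[(a)] $|x_\alpha-y|\leq s^{1/4}$ whenever $y\in C_\alpha$ and one of $y$, $x_\alpha$ lies in the ball;
\item[(b)] the ball contains at most $C_0s^d$ sites;
\item[(c)] at most $s^{1/4}$ indices $i$ with $m_i<s^{-d}$ have a site in the ball.
\end{enumerate}
Let $\rho(x)$ be the least integer $s_0\geq10^4$ such that $B(x,s)$ is regular for all $s\geq s_0$.
\end{definition}

For $\xi\in(2\pi/L)\Z^d$, set $\hat f(\xi)=n^{-1/2}\int_\T f(y)e^{-i\xi\cdot y}dy$ and $s_f(\xi)=\E|\hat f(\xi)|^2$. Let $P$ be the Fourier projection onto $\cK=\{0<|\xi|\leq1\}$, and put
$$\|f\|_{-1}^2=\sum_{\xi\in\cK}\frac{|\hat f(\xi)|^2}{|\xi|^2},\qquad\Lambda_n=\sum_{\xi\in\cK}\frac1{|\xi|^4},\qquad J=\nabla(-\Delta)^{-1}P\mu.$$
The order of $\Lambda_n$ is $n^{4/3}$ for $d=3$, $n\log n$ for $d=4$, and $n$ for $d\geq5$. The Fourier transform of the unit ball does not vanish for $|\xi|\leq1$, so every finite measure $\Theta$ on $\T$ satisfies
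\begin{equation}\label{measure}
\|P\Theta\|^2\leq C\int_\T|\Theta(B(x,1))|^2dx.
\end{equation}
The next statement is proved in the Appendix.

\begin{proposition}\label{geometry}
\begin{enumerate}
\item Every moment of $\sup_U\rho$ is bounded uniformly in $n$.
\item $\E\|Z-J\|_{-1}^2\leq Cn$.
\item The weights $u_\alpha-\varphi(0)$ converge in probability to those of a Laguerre tessellation of $\R^d$ whose cell volumes are the marks of $\eta$. This tessellation is a function of $\eta$ that commutes with isometries.
\end{enumerate}
\end{proposition}

We denote by $Z_\infty$ the value of $Z(0)$ in the limiting tessellation. Point 3 implies that integrals over given cells and facets converge as well.

\begin{lemma}\label{ergodic}
Let $f_n$ be stationary fields on $\T$. Assume that $f_n(y)\to f(y)$ in $L^2(\p)$ for every $y$, where $f$ is a translation-equivariant function of $\eta$. Then $\av{f_n}\to\E f(0)$ in $L^2(\p)$, and
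$$\lim_{\delta\to0}\limsup_n\frac1n\sum_{0<|\xi|\leq\delta}s_{f_n}(\xi)=0.$$
\end{lemma}
\begin{proof}
Both $\E|\av{f_n}-\E f(0)|^2$ and the normalized sum are at most $C$ times the second moment of the average of $f_n-\E f(0)$ over $B(0,1/\delta)$. Let $n\to\infty$ and apply the mean ergodic theorem to $f$.
\end{proof}

\section{An exact change of measure}

In this section $N\geq2$ and $X=(X_1,\ldots,X_N)$ are fixed, and $Y_1,\ldots,Y_N$ are independent and uniform on $\T$. Write $c(x,y)=\frac12{\rm dist}(x,y)^2$. Let $\mathsf M_i$ be the optimal matching of $Y_1,\ldots,Y_{N-1}$ with the points $X_j$, $j\neq i$, and let $-u_i$ be its cost. We use the tessellation with these weights.

Leave-one-out cells of this kind appear in conformal prediction \cite{Nd}. That the $\mathsf M_i$ form a spanning tree is proved by Caracciolo, Sicuro and Sportiello \cite{CSS}. For matrices with independent entries, Mordant \cite{Mor} uses a related change of variables to dual potentials. We need the following exact law.

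\begin{lemma}\label{tree}
Almost surely $u\in\cU$, the points $Y_1,\ldots,Y_{N-1}$ lie on facets, and these facets are the edges of a spanning tree $\tau$ on $\{1,\ldots,N\}$. Denote by $y_e$ the point on the facet $e$. The law of $(u,\tau,(y_e)_{e\in\tau})$ is
\begin{equation}\label{law}
\frac{(N-1)!}{n^{N-1}}\;du\prod_{e\in\tau}\frac{\cH(dy_e)}{|[T]|},
\end{equation}
with counting measure on the trees, and $du=du_1\cdots du_{N-1}$ under the normalization $u_N=0$. If $Y_N\in C_i$, the optimal matching pairs $Y_N$ with $X_i$, and each $y_e$ with the endpoint of $e$ that is farther from $i$ in $\tau$.
\end{lemma}
\begin{proof}
Call a pair $(X_j,y)$ {\sl tight} if $y\in C_j$. Fix $i$, and let $y_j$ be the partner of $X_j$ in $\mathsf M_i$. For $j\neq i$, give the arc $l\to j$ the length $c(X_l,y_j)-c(X_j,y_j)$. Since $\mathsf M_i$ is optimal, no cycle has negative length. A matching that omits $X_j$ differs from $\mathsf M_i$ by a path from $i$ to $j$ and some cycles. Hence $u_i-u_j$ is the length of a shortest path from $i$ to $j$. The triangle inequality for shortest paths reads
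$$u_l-c(X_l,y_j)\leq u_j-c(X_j,y_j),$$
with equality along shortest paths. So $\mathsf M_i$ uses only tight pairs, and the bipartite graph of tight pairs $(X_j,Y_k)$, $k<N$, is connected.

Each $Y_k$ has degree at least two in this graph, because if $\mathsf M_1$ pairs it with $X_j$, then $\mathsf M_j$ does not. A cycle of tight pairs would have zero alternating cost. This has probability zero, as $c(X_j,\cdot)-c(X_l,\cdot)$ is piecewise affine with non-zero gradient. The graph is thus a tree with $2N-2$ edges, and each $Y_k$ has degree exactly two.

Conversely, take any weights $u$ and any points on a spanning tree of facets. Orienting the tree away from $i$ gives a tight matching that omits $X_i$. Tight matchings are optimal, and this one costs $-u_i$ plus a constant independent of $i$. So the weights of these points are $u$. The same remark proves the last assertion of the lemma.

Finally, once it is specified which pair $\{j,l\}$ is joined by each $Y_k$, the weights are determined by the equations $u_j-u_l=c(X_j,Y_k)-c(X_l,Y_k)$. The left-hand sides are unimodular coordinates for $u$, and the right-hand sides have gradients of length $|[T]|$. The coarea formula gives (\ref{law}), where $(N-1)!$ counts the labelings of the edges. The weights for which some cell is non-empty and has zero volume form a null set, so $u\in\cU$ a.s.
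\end{proof}

\begin{theorem}[Change of measure]\label{girsanov}
Let $g$ be continuous, and put
$$\Xi=\frac{e^{S_n(g)}}{\av{e^{g(Z)}}^N},\qquad\widetilde m_i=\frac1{\av{e^{g(Z)}}}\int_{C_i}e^{g(Z(y))}dy.$$
Then $\Xi$ is a probability density, and under $\Xi\,d\p$ the vector $\widetilde m/n$ is uniform on the simplex.
\end{theorem}
\begin{proof}
Let $w_i(u)=n^{-1}\int_{C_i}e^{g(Z)}$ and $|w|=\sum_iw_i$. The matrix $(\partial w_j/\partial u_l)$ has zero row sums. By (\ref{variation}), for $l\neq j$ the quantity $-\partial w_j/\partial u_l$ is the integral of $e^{g(Z)}/(n|[T]|)$ over the facets between $C_j$ and $C_l$, with $Z$ evaluated from the side of $C_j$. Lemma \ref{tree} therefore gives, for $f\geq0$,
$$\E[e^{S_n(g)}f(u)]=(N-1)!\int_\cU f(u)\sum_iw_i\,\delta_i\,du,\qquad\delta_i=\sum_\tau\prod_{j\neq i}\Big(-\frac{\partial w_j}{\partial u_{p(j)}}\Big).$$
The last sum runs over the trees on $\{1,\ldots,N\}$, and $p(j)$ is the neighbor of $j$ in the direction of $i$. By the directed matrix-tree theorem, $\delta_i$ is the common value of the cofactors in row $i$ of $(\partial w_j/\partial u_l)$. Hence the map $(s,u)\mapsto s\,w(u)$ has Jacobian $s^{N-1}\sum_iw_i\delta_i$. In polar coordinates, this says that the map $u\mapsto w/|w|=\widetilde m/n$ has Jacobian $|w|^{-N}\sum_iw_i\delta_i$, which is positive.

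The latter map is proper from $\cU$ to the open simplex, because $w_i$ is comparable to $m_i$. It is thus a covering, and a bijection since $\cU$ is connected and the simplex is simply connected. Take $f=|w|^{-N}\Psi(w/|w|)$, change variables, and recall that the uniform density on the simplex is $(N-1)!$.
\end{proof}

The announced splitting is
\begin{equation}\label{split}
S_n(g)=R_n(g)+N\av{g(Z)},
\end{equation}
which defines the {\sl remainder} $R_n(g)$.

\begin{corollary}\label{dirichlet}
Conditionally on $X$, the vector $m/n$ is uniform on the simplex, and for continuous $g$,
$$\E R_n(g)=0,\qquad\E R_n(g)^2=N\,\E\big[\av{g(Z)^2}-\av{g(Z)}^2\big],\qquad\E e^{R_n(g)}\leq e^{N\|g\|_\infty^2/2}.$$
\end{corollary}
\begin{proof}
The first claim is the case $g=0$. Next, replace $g$ by $\lambda g$ and expand the identity $\E\,\Xi=1$ to second order in $\lambda$. For the last bound, use Hoeffding's lemma $\log\av{e^{g(Z)}}\leq\av{g(Z)}+\|g\|_\infty^2/2$.
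\end{proof}

Now let $N$ and $X$ be random again. Given all the points, let $n\bar E$ have the Gamma$(N)$ law, and put $E_i=\bar Em_i$. Then the $E_i$ are independent standard exponential variables, independent of $X$ given $N$. {\sl From now on we identify the tessellation of this section with the tessellation of $\eta$.} Since $\E[R_n(g)\mid X]=0$, a uniformly chosen edge has the law of $Z(0)$, and it converges in law to $Z_\infty$.

\section{Upper bounds on Malliavin derivatives}

Let $g\in\cC^1$, and let $\kappa\in C^1(\T)$ be deterministic with $|\kappa|,|\nabla\kappa|\leq1$. Set
$$\gamma=\kappa\,g(Z),\qquad H=\int_\T\gamma.$$
Let $\chi$ be the periodic cell function with $\av\chi=0$ and
\begin{equation}\label{corrector}
\cE(\chi-\gamma,\psi)=0\quad\text{for every periodic cell function }\psi.
\end{equation}
In particular $\cE(\chi)\leq\cE(\gamma)$. By (\ref{variation}), a variation of the weights changes $H$ by $\cE(\chi,\dot u)=\sum_i\chi_i\dot m_i$. Therefore
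\begin{equation}\label{derivative}
\partial_iH=\chi_i/\bar E.
\end{equation}
Differentiation with respect to the masses is also the starting point of \cite{Feng}. In the language of homogenization $\chi$ is a corrector, and combining its equation with a Poincar\'e inequality is an idea of Gloria and Otto \cite{GO}. Here the relation $\nu=[T]/|[T]|$ allows us to solve for $\chi$ up to local errors, without ever differentiating the coefficients of (\ref{corrector}).

\subsection{Main estimates}

We need a slowly varying majorant of $\rho$. For $K\geq2$ and $\varepsilon\in(0,1)$, to be chosen depending only on $d$ and $g$, define $r(x)$ by
$$r(x)^K=\sup_y\big(\rho(y)^K-\varepsilon|x-y|\big).$$
All moments of $r(0)$ are bounded, by Proposition \ref{geometry}. Moreover $|\nabla r|\leq\varepsilon r^{1-K}$, so $r$ is comparable to $r(x)$ on $B(x,2r(x))$. Let $B_x=B(x,r(x))$, and write $\bar f(x)$ for the average of $f$ over $B_x$. Property (b) gives
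\begin{equation}\label{average}
\sum_i\bar f(X_i)\leq C\int_\T f\qquad\text{for }f\geq0.
\end{equation}

\begin{proposition}\label{main}
Let $b=\kappa\nabla g(Z)-g(Z)\nabla\kappa$ and $A=\Delta^{-1}\dv Pb$. Then, uniformly in $\kappa$,
$$\E\sum_i\chi_i^2\leq C\big(n+\E\|A\|^2\big),\qquad\E\sum_i|\chi_i-\bar A(X_i)|^2\leq C\sqrt{n\big(n+\E\|A\|^2\big)}.$$
\end{proposition}
\begin{proof}
Until we take expectations, the constants do not depend on $\varepsilon$.

{\sl Step 1: local oscillation.} Fix $x$ and write $r=r(x)$. At most $Cr^d$ cells meet $B_x$, and they are convex with diameter at most $4r^{1/4}$. So the area of $\Sigma\cap B_x$ is bounded by $C$ times a fixed power of $r$, and so are $|[T]|$, $|\gamma|$ and $|[\gamma]|/|[T]|$ in $B_x$. Put
$$e(x)=r(x)^p\big(1+\Gamma(\chi)(B_x)\big),$$
with $p=p(d,g)$ large enough for the estimates of Steps 1 and 2. The $L^1$ Poincar\'e inequality and Cauchy--Schwarz give
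$$\int_{B_x}|\chi-\bar\chi(x)|\leq Cr\int_{\Sigma\cap B_x}|[\chi]|\,d\cH\leq Cr^{-d}e(x)^{1/2}.$$
We claim that
\begin{equation}\label{osc}
|\chi_\alpha-\bar\chi(x)|^2\leq Ce(x)\qquad\text{whenever }x_\alpha\in B(x,r/2).
\end{equation}
The previous display gives this bound for each cell contained in $B_x$ whose volume is at least $r^{-d}$. Call such volumes large.

For the other cells, apply (\ref{corrector}) to the indicator of a proper set $I$ of indices. It shows that at some point of some facet leading out of $I$ one has $[\chi]\geq[\gamma]$. Start with $I$ reduced to the index of $\alpha$, and repeatedly adjoin the cell beyond such a facet, lifted next to the cells already chosen. By (c), a cell $\beta$ of large volume is reached in at most $r^{1/4}$ steps. By (a), all the chosen cells lie in $B_x$. Thus $\chi_\alpha\leq\chi_\beta+r^{1/4}\sup_{B_x}|[\gamma]|$. The lower bound is symmetric, and (\ref{osc}) follows. Running the same procedure through all indices gives the crude bound $|\chi_i|\leq N\sup|[\gamma]|$ used in Remark \ref{convention}.

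{\sl Step 2: large scales.} Let $\phi=\chi-\gamma$. Its distributional gradient is $[\phi]\nu\,\cH|_\Sigma+b\,dy$. For a smooth periodic $\psi$, the ratio $[\psi\circ T]/|[T]|$ is the average of $\nu\cdot\nabla\psi$ over the segment $[x_\alpha,x_\beta]$. We test (\ref{corrector}) with $\psi\circ T$, and write $\nabla\psi(y)-\nabla\psi(x')$, for $x'$ in this segment, as an integral of $\nabla^2\psi$ along $[x',y]$. This yields
$$\int_\Sigma[\phi]\,\nu\cdot\nabla\psi\,d\cH=\int\nabla^2\psi:d\Theta.$$
Here $\Theta$ is the matrix-valued measure that spreads the mass $[\phi](y)\,\nu\otimes(y-x')\,\cH(dy)$ uniformly on $[x',y]$, with $x'$ uniform on $[x_\alpha,x_\beta]$. Hence $\Delta\phi=\dv b-\nabla^2:\Theta$, and so
\begin{equation}\label{identity}
P\chi=A+P\gamma-\Delta^{-1}\nabla^2:P\Theta.
\end{equation}
By (a), only points $y\in B_x$ contribute to $\Theta$ on $B(x,1)$. Therefore
\begin{equation}\label{theta}
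|\Theta(B(x,1))|^2\leq Ce(x).
\end{equation}
Next, $\|\chi-P\chi\|^2$ is at most $C$ times the integral of the squared oscillation of $\chi$ on unit balls, which is controlled by (\ref{osc}). Set
$$\cD=\int_\T r^{p+d}\,\big(dy+d\Gamma(\chi)\big),\qquad\text{so that}\qquad\int_\T e+\sum_ie(X_i)\leq C\cD.$$
From (\ref{measure}), (\ref{identity}) and (\ref{theta}), and then from (\ref{average}) and (\ref{osc}), we obtain
\begin{equation}\label{close}
\|\chi-A\|^2\leq C\cD,\qquad\sum_i|\chi_i-\bar A(X_i)|^2\leq C\cD.
\end{equation}

{\sl Step 3: weighted energy.} Choose $K=p+2d$, and test (\ref{corrector}) with $\omega^2\chi$, where $\omega=(r\circ T)^{p+d}$. Writing $\{\cdot\}$ for the mean of the values on the two sides of a facet, we have $[\omega^2\chi]=\{\omega^2\}[\chi]+2\{\chi\}\{\omega\}[\omega]$. Young's inequality gives
$$\int\{\omega^2\}\,d\Gamma(\chi)\leq C\int\{\omega^2\}\,d\Gamma(\gamma)+C\int\{\chi\}^2\,d\Gamma(\omega).$$
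Since $|[\omega]|\leq C\varepsilon r^{-d}|[T]|$, one has $\Gamma(\omega)(\partial C_\alpha)\leq C\varepsilon^2$ for every cell. So, for some $p'=p'(d,g)$,
$$\int r^{2(p+d)}d\Gamma(\chi)\leq C\int_\T r^{p'}+C\varepsilon^2\sum_i\chi_i^2.$$
On the other hand, $\sum_i\chi_i^2\leq C\|A\|^2+C\cD$ by (\ref{average}) and (\ref{close}). We fix $\varepsilon$ small enough to absorb the last term, and take expectations:
\begin{equation}\label{weighted}
\E\sum_i\chi_i^2+\E\int r^{2(p+d)}d\Gamma(\chi)\leq C\big(n+\E\|A\|^2\big).
\end{equation}
Finally $\E\cE(\chi)\leq\E\cE(\gamma)\leq Cn$. By Cauchy--Schwarz and (\ref{weighted}), $\E\cD\leq C\sqrt{n(n+\E\|A\|^2)}$, and (\ref{close}) completes the proof.
\end{proof}

\subsection{Low frequencies}

For $\kappa=1$ we have $\|A\|\leq\|\nabla g(Z)\|_{-1}$. The Fourier coefficients in this norm are themselves functionals of the type $H$. A second application of Proposition \ref{main} therefore closes the estimate.

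\begin{proposition}\label{frequencies}
Let $f\in\cC^1$.
\begin{enumerate}
\item $\E\|f(Z)\|_{-1}^2\leq C\Lambda_n$.
\item If $d\geq5$, then $\sum_{0<|\xi|\leq\delta}|\xi|^{-2}s_{f(Z)}(\xi)\leq Cn\sqrt\delta$ for $\delta\leq1$.
\item If $d\in\{3,4\}$ and $\E\nabla f(Z_\infty)=0$, then $\E\|f(Z)\|_{-1}^2=o(\Lambda_n)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $\xi\in\cK$, the Fourier coefficient of $f(Z)$ is centered by stationarity. Apply Lemma \ref{hardy}, (\ref{derivative}) and Proposition \ref{main}, with $\kappa$ the real and the imaginary part of $e^{i\xi\cdot y}$. We get
$$s_{f(Z)}(\xi)\leq C+\frac Cn\sum_{\zeta:\ \xi+\zeta\in\cK}\frac{s_{\nabla f(Z)}(\zeta)+|\xi|^2s_{f(Z)}(\zeta)}{|\xi+\zeta|^2}.$$
By Parseval's identity, $s_{f(Z)}$ and $s_{\nabla f(Z)}$ have total mass at most $Cn$. Summing over $\xi$ gives
$$\sum_{0<|\xi|\leq\delta}\frac{s_{f(Z)}(\xi)}{|\xi|^2}\leq Cn\delta^{d-2}+\frac Cn\sum_\zeta s_{\nabla f(Z)}(\zeta)W_\delta(\zeta),\qquad W_\delta(\zeta)=\sum_{\substack{0<|\xi|\leq\delta\\ \xi+\zeta\in\cK}}\frac1{|\xi|^2|\xi+\zeta|^2}.$$
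Cauchy--Schwarz shows that $W_1\leq\Lambda_n$, and that $W_\delta\leq Cn\sqrt\delta$ when $d\geq5$. This proves Points 1 and 2.

For Point 3, note that $W_1(\zeta)\leq Cn|\zeta|^{-2}$, since $|\xi|$ or $|\xi+\zeta|$ is at least $|\zeta|/2$. For fixed $\delta'>0$, the terms with $|\zeta|>\delta'$ thus contribute $O(n)=o(\Lambda_n)$. By Lemma \ref{ergodic} and the assumption on $f$, the remaining terms, including $\zeta=0$, contribute a fraction of $\Lambda_n$ that vanishes as $n\to\infty$ and then $\delta'\to0$.
\end{proof}

\subsection{Convergence of the derivative for $d\geq5$}

\begin{proposition}\label{local}
Let $d\geq5$, $g\in\cC^2$ and $H=\int_\T g(Z)$. Then $DH$ converges in $L^2(\p\otimes dx|_U\otimes e^{-t}dt)$.
\end{proposition}
\begin{proof}
We write $\chi^n,\gamma^n$ for the objects on the torus. By (\ref{derivative}) and Lemma \ref{hardy}, applied to the difference of two values of $n$, it suffices to prove two things: that $\chi^n_\alpha$ converges in probability for each site, and that $\sum_{X_i\in U}(\chi_i^n)^2$ is uniformly integrable. By Proposition \ref{frequencies}, the right-hand side of (\ref{weighted}) is $O(n)$. By (\ref{close}), so is $\E\|\chi^n\|^2$.

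{\sl Step 1: the jumps converge.} Let $(\eta,\chi)$ be a subsequential limit in law of $(\eta,\chi^n)$. Then $\chi$ is a jointly stationary cell function on the limiting tessellation. Both $\sum_{x_\alpha\in U}\chi_\alpha^2$ and $\Gamma(\chi)(U)$ are integrable, and $\Gamma(\chi-\gamma,\psi)(\R^d)=0$ for each finitely supported cell function $\psi$.

Let $f$ be any jointly stationary cell function with the same two integrability properties. Take $\psi=\vartheta(T/M)f$, where $\vartheta\geq0$ is smooth, non-zero and supported in $B(0,1)$. With probability tending to one as $M\to\infty$, all cells with a site in $B(0,2M)$ satisfy $\int_{\partial C_\alpha}|[T]|\,d\cH\leq M$. By Cauchy--Schwarz, the term containing the jumps of $\vartheta(T/M)$ is therefore $O(M^{d-1/2})$ in probability. The ergodic theorem, applied to the other term, gives
\begin{equation}\label{stationary}
\E\,\Gamma(\chi-\gamma,f)(U)=0.
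\end{equation}
Couple two limits $\chi,\chi'$ so that they are independent given $\eta$, and use (\ref{stationary}) for both with $f=\chi-\chi'$. Then $\Gamma(\chi-\chi')=0$. So the limiting jumps are a function of $\eta$ that does not depend on the subsequence, and the jumps of $\chi^n$ converge to them in probability.

{\sl Step 2: no energy is lost.} Let $B$ be a ball. By stationarity and (\ref{corrector}), $\E\Gamma(\chi^n)(B)=\E\Gamma(\chi^n,\gamma^n)(B)$. The variable on the right is bounded in $L^{3/2}$, since $\Gamma(\gamma^n)(B)$ has bounded moments of all orders. So its mean converges to $\E\Gamma(\chi,\gamma)(B)$, which equals $\E\Gamma(\chi)(B)$ by (\ref{stationary}). Hence $\Gamma(\chi^n)(B)$ converges in $L^1$.

It follows that $e(0)$ is uniformly integrable on $\{r(0)\leq M\}$, for every $M$. By stationarity and (\ref{weighted}), $\E[e(0);r(0)>M]\leq C/M$. Thus $e(0)$ is uniformly integrable, and the same argument applies to $\sum_{X_i\in U}e(X_i)$.

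{\sl Step 3: the values converge.} Let $\chi^n_M(y)$ be the average of $\chi^n$ over $B(y,M)$. The fields $\chi^n(y)-\chi^n_M(y)$ and $\Theta(B(y,1))$ depend only on nearby cells and jumps, so they converge in probability. By (\ref{osc}), (\ref{theta}) and Step 2, they converge in $L^2$.

Now use (\ref{identity}), applying Lemma \ref{ergodic} to $\gamma^n$ and $\Theta(B(\cdot,1))$, and Point 2 of Proposition \ref{frequencies} to $A$. This shows that $\limsup_nn^{-1}\sum_{|\xi|\leq\delta}s_{\chi^n}(\xi)\to0$ as $\delta\to0$. Consequently $\limsup_n\E\chi^n_M(0)^2\to0$ as $M\to\infty$. So $\chi^n(0)$ is Cauchy in $L^2$, and by Step 1 every $\chi^n_\alpha$ converges in probability.

It remains to check uniform integrability. By (\ref{osc}), $(\chi_i^n)^2\leq2M^2+2\bar f(X_i)+Ce(X_i)$, where $f=(\chi^n)^2\1_{\{|\chi^n|>M\}}$. By (\ref{average}), $\E\sum_{X_i\in U}\bar f(X_i)\leq C\,\E f(0)$, which is uniformly small for large $M$.
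\end{proof}

\section{Limit theorems for edge statistics}

\subsection{The remainder}

\begin{lemma}\label{joint}
Let $d\geq3$, let $f$ be bounded and continuous, and let $\Pi_n$ be a local polynomial. Then $n^{-1/2}(R_n(f),\Pi_n)$ converges in law, with its second moments, to a centered Gaussian vector. The first component has variance $v=\Var f(Z_\infty)$.
\end{lemma}
\begin{proof}
Fix $t\in\R$, and apply Theorem \ref{girsanov} to $\lambda f$ with $\lambda=t/\sqrt n$. A Taylor expansion and Lemma \ref{ergodic} give
$$\log\Xi=t\,n^{-1/2}R_n(f)-t^2v/2+o_\p(1).$$
By Jensen's inequality $\Xi\leq e^{\lambda R_n(f)}$, so $\Xi$ is bounded in $L^2$ by Corollary \ref{dirichlet}.

Let $\widetilde\Pi_n$ be the value of $\Pi_n$ at the marks $\widetilde E_i=\bar E\widetilde m_i$. Under $\Xi\,d\p$, it has the law of $\Pi_n$ under $\p$. If $f_i$ is the average of $f(Z)$ over $C_i$, then
$$\widetilde E_i-E_i=\lambda E_i\big(f_i-\av{f(Z)}\big)+O(\lambda^2E_i).$$
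Up to a constant, $\Pi_n$ is a sum of smooth compactly supported kernels over tuples of nearby points. Therefore
$$n^{-1/2}(\widetilde\Pi_n-\Pi_n)=\frac tn\sum_iE_i\big(f_i-\av{f(Z)}\big)\partial_i\Pi_n+o_\p(1)=t\beta+o_\p(1),$$
for a constant $\beta$ independent of $t$. The last step is Lemma \ref{ergodic}, applied to the sums over $X_i\in y+U$.

Any subsequential limit $(\mathsf R,\mathsf P)$ of $n^{-1/2}(R_n(f),\Pi_n)$ thus satisfies
$$\E\,e^{t\mathsf R+is\mathsf P}=e^{t^2v/2-ist\beta}\,\E\,e^{is\mathsf P},\qquad s,t\in\R.$$
Since $\mathsf P$ is a centered Gaussian variable with a fixed variance, this identifies the limit as Gaussian. The second moments converge because the fourth moments are bounded.
\end{proof}

\subsection{Dimensions five and higher}

\begin{theorem}[CLT for edge statistics]\label{high}
Let $d\geq5$. For $g,h\in\cC^2$ the limit
$$\mathsf C(g,h)=\lim_{n\to\infty}n^{-1}\Cov(S_n(g),S_n(h))$$
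exists and is finite. For all $g_1,\ldots,g_m\in\cC^2$, the vector $n^{-1/2}(S_n(g_j)-\E S_n(g_j))_{j\leq m}$ converges in law to a centered Gaussian vector with covariance $\mathsf C(g_j,g_l)$. Moreover, $\mathsf C(g,g)>0$ whenever $\p(\nabla g(Z_\infty)\neq0)>0$.
\end{theorem}
\begin{proof}
By linearity it is enough to consider one function $g$. Let $H=\int_\T g(Z)$ and $\bar g=\E g(Z_\infty)$. By (\ref{split}),
$$S_n(g)=R_n(g)+\big(H+\bar g(N-n)\big)+(N-n)\big(\av{g(Z)}-\bar g\big).$$
The last term is $o(\sqrt n)$ in $L^2$, by Lemma \ref{ergodic} and the moment bounds. Fix $\varepsilon>0$. By Proposition \ref{local} and Lemma \ref{approx}, the middle term, once centered, is asymptotically within $\varepsilon\sqrt n$ in $L^2$ of a local polynomial. By Corollary \ref{dirichlet}, $R_n(g)$ is within $\varepsilon\sqrt n$ of $R_n(f)$, where $f$ is a bounded truncation of $g$. Apply Lemma \ref{joint} and let $\varepsilon\to0$. This gives the CLT and the convergence of the variance.

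Now assume that $\mathsf C(g,g)=0$. Condition on $X$, $u$, $Y_N$ and the tree of facets $\tau$. By Lemma \ref{tree}, the edges $Z_i$ other than that of $Y_N$ are then independent. Each is uniform on a $(d-1)$-dimensional polytope $\Phi_i$, the image of a facet of $C_i$ under $y\mapsto X_i-y$. So, if $I$ is a uniformly chosen index, the variance of $g$ on $\Phi_I$ tends to zero in probability.

By Proposition \ref{geometry}, $\Phi_I$ stays bounded in probability. Its normal is the direction from $X_I$ to a nearby Poisson point, so every limit law of the normal is absolutely continuous. Its area stays away from zero in probability. Indeed, by (\ref{law}), given $X$ and $u$ the tree $\tau$ is a weighted uniform spanning tree with conductances ${\rm area}/|[T]|$. By Kirchhoff's formula \cite[Chapter 4]{LyP}, a facet belongs to $\tau$ with probability equal to its conductance times the effective resistance between its two cells. These resistances are tight, since any two cells of the limiting tessellation are joined by a path of facets of positive area.

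Along a subsequence, $(\Phi_I,Z_I)$ therefore converges in law to a pair $(\Phi,Z_\infty)$. Here $\Phi$ is a convex set of dimension $d-1$ that contains $Z_\infty$ and on which $g$ is constant. Suppose that $\nabla g(Z_\infty)\neq0$. Then some line through two rational points meets the relative interior of $\Phi$ at a point where $\nabla g\neq0$, and there the normal is $\pm\nabla g/|\nabla g|$. So the normal belongs to a fixed countable union of $C^1$ curves. This is a null set of the sphere, and hence $\nabla g(Z_\infty)=0$ a.s.
\end{proof}

\subsection{Dimensions three and four}

For $g\in\cC^2$, let $Q_g=\E\nabla^2g(Z_\infty)$, and define
$$a_\xi=\frac{\xi\cdot Q_g\xi}{|\xi|^4},\qquad h_{n,g}\big((x,t),(y,s)\big)=\frac{ts}{2n}\sum_{\xi\in\cK}a_\xi\,e^{i\xi\cdot(x-y)}.$$

\begin{theorem}[Reduction to the second chaos]\label{low}
Let $d\in\{3,4\}$. For every $g\in\cC^2$,
\begin{equation}\label{reduction}
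\Var\big(S_n(g)-I_2(h_{n,g})\big)=o(\Lambda_n).
\end{equation}
The following limits hold jointly for finitely many $g\in\cC^2$, with convergence of covariances.
\begin{enumerate}
\item If $d=3$, then, with independent standard Gaussian variables $G_k$,
$$n^{-2/3}\big(S_n(g)-\E S_n(g)\big)\ \overset{\rm law}{\longrightarrow}\ \frac1{4\pi^2}\sum_{k\in\Z^3\setminus\{0\}}\frac{k\cdot Q_gk}{|k|^4}\,(G_k^2-1).$$
\item If $d=4$, then $(n\log n)^{-1/2}(S_n(g)-\E S_n(g))$ converges in law to a centered Gaussian family with covariance
$$(g,h)\longmapsto\frac{\tr Q_g\,\tr Q_h+2\tr(Q_gQ_h)}{384\,\pi^2}.$$
\end{enumerate}
\end{theorem}
\begin{proof}
Write $Q=Q_g$ and $H=\int_\T g(Z)$. By (\ref{split}) and Corollary \ref{dirichlet}, $S_n(g)-H$ is $O(\sqrt n)$ in $L^2$. We compare $H$ with
$$F=\frac12\int_\T J\cdot QJ=\frac12\sum_{\xi\in\cK}a_\xi|\hat\mu(\xi)|^2.$$
One has $\partial_iF=A_0(X_i)$, where $A_0=\Delta^{-1}\dv(QJ)$. Let $A$ be as in Proposition \ref{main}, with $\kappa=1$. Apply Point 3 of Proposition \ref{frequencies} to the components of $\nabla g(z)-Qz$, and use Point 2 of Proposition \ref{geometry}:
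$$\E\|A-A_0\|^2\leq2\,\E\|\nabla g(Z)-QZ\|_{-1}^2+C\,\E\|Z-J\|_{-1}^2=o(\Lambda_n).$$
Since $\E\|A\|^2\leq C\Lambda_n$ and $n=o(\Lambda_n)$, Proposition \ref{main} and (\ref{average}) give
$$\E\sum_i|\chi_i-\bar A_0(X_i)|^2=o(\Lambda_n).$$
The field $\nabla A_0$ and its derivatives are single Poisson integrals, with spatial kernels bounded in $L^2\cap L^\infty$. So $\sup_U|\nabla A_0|$ has bounded moments, and $\E\sum_i|\bar A_0(X_i)-A_0(X_i)|^2\leq Cn$. Also, $(1-1/\bar E)^2\sum_iA_0(X_i)^2$ has mean $O(\Lambda_n/n)$, by H\"older's inequality. Lemma \ref{hardy} and (\ref{derivative}) now give $\Var(H-F)=o(\Lambda_n)$. By the product formula, $F-\E F$ is the sum of $I_2(h_{n,g})$ and of a single integral with variance $O(n)$. This proves (\ref{reduction}).

Note that $\Var I_2(h_{n,g})=2\sum_\cK a_\xi^2$. Let $d=3$. The frequencies $\xi=2\pi k/L$ with $|k|>M$ carry variance at most $CL^4/M$. By Theorem \ref{pz}, the finitely many remaining $\hat\mu(\xi)$ converge to circular complex Gaussian variables of variance $2$, which are independent apart from the relation $\hat\mu(-\xi)=\overline{\hat\mu(\xi)}$. Point 1 follows by grouping $k$ with $-k$.

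Let $d=4$, and write $h=h_{n,g}$. Parseval's identity and the bound $|h|\leq Cts$ give
$$\|h\star_1^1h\|_{L^2}^2\leq C\sum_\cK a_\xi^4\leq Cn^2,\qquad\|h\star_2^1h\|_{L^2}^2\leq C\Lambda_n^2/n,\qquad\|h\|_{L^4}^4\leq C\Lambda_n.$$
All three are $o(\Lambda_n^2)$, so Theorem \ref{pz} applies. Finally, with $\theta$ uniform on the unit sphere of $\R^4$,
$$\frac2{n\log n}\sum_\cK a_\xi^2\longrightarrow\frac{\E(\theta\cdot Q\theta)^2}{16\pi^2}=\frac{(\tr Q)^2+2\tr Q^2}{384\,\pi^2}.$$
Point 2 follows by polarization.
\end{proof}

\begin{remark}
The limit in Point 1 is non-Gaussian as soon as $Q_g\neq0$. When $Q_g=0$, Theorem \ref{low} only says that the fluctuations have smaller order.
\end{remark}

\section{Examples}

\noindent{\bf Example 1 (The optimal cost).} For $g(z)=|z|^2$, the matrix $Q_g$ is twice the identity. We obtain Poisson two-sample counterparts of the one-sample theorems of \cite{FM,Feng} for $d\geq3$. The limit is $(2\pi^2)^{-1}\sum_k|k|^{-2}(G_k^2-1)$ for $d=3$, and Gaussian with variance $1/(4\pi^2)$ for $d=4$. For $d\geq5$ it is Gaussian, and the variance divided by $n$ has a positive limit.\\

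\noindent{\bf Example 2 (Empirical moments of the edge lengths).} Let $g_j(z)=|z|^{p_j}$ with $2\leq p_1<\cdots<p_m$. By isotropy,
$$Q_{g_j}=\frac{p_j(p_j+d-2)}d\;\E|Z_\infty|^{p_j-2}\;{\rm Id}.$$
So for $d=3,4$ the limiting covariance matrix has {\sl rank one}: the fluctuation of the cost determines those of all the higher moments. For $d\geq5$ it has {\sl full rank}. Indeed, a non-trivial linear combination of the $g_j$ has non-zero gradient almost everywhere, and $Z_\infty$ has a density because it is one of the points of a Poisson process.\\

\noindent{\bf Example 3 (The sum of the edges).} Since $Z$ is a periodic gradient, $\av Z=0$. So $S_n(g)=R_n(g)$ for linear $g$, and Corollary \ref{dirichlet} gives the exact identity
$$\E\Big|\sum_iZ_i\Big|^2=\E\sum_i|Z_i|^2.$$
By Lemma \ref{joint} and truncation, $n^{-1/2}\sum_iZ_i$ converges in every dimension $d\geq3$ to a centered Gaussian vector with covariance $d^{-1}\E|Z_\infty|^2\,{\rm Id}$.

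\section{Appendix: proof of Proposition \ref{geometry}}

For equal masses, related estimates are obtained in \cite{GHO,GH,Feng}, and the uniqueness of the stationary optimal allocation is due to Huesmann and Sturm \cite{HS}. We give direct proofs for exponential masses. They use Section 3, but not Sections 4 and 5.\\

\noindent{\bf (I) Moments.} Condition on $N\in[n/2,2n]$. We use the known bound $\E\sum_i|Z_i|^2\leq Cn$ (see \cite{GT}). Any two lifted edges $(x,y)$, $(x',y')$ of the optimal matching satisfy $(x'-x)\cdot(y'-y)\geq0$. With $\ell=|x-y|$, this implies
\begin{equation}\label{monotone}
|y'-(x+y)/2|\leq\ell/10\quad\Longrightarrow\quad|x'-y'|\geq\ell/3.
\end{equation}
For $s\geq1$, let $p(s)$ be the probability that $s\leq|Z_i|<2s$ for some $X_i\in B(0,s)$. It vanishes for $s>\sqrt d\,L$. For smaller $s$, outside an event of probability $Ce^{-cs^d}$, every ball of radius $s/10$ in $B(0,3s)$ contains at least $cs^d$ lifts of the $Y_j$. By (\ref{monotone}), an edge as above then forces the edges with $y'\in B(0,3s)$ to cost at least $cs^{d+2}$ in total. Markov's inequality gives $p(s)\leq Cs^{-2}$.

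We improve this bound by convexity. Given $X$, the vector $(Z_i)$ is uniform on the set of $z\in\R^{dN}$ such that
$$\sum_i|z_i|^2\leq\sum_i|z_i+X_{\sigma(i)}-X_i+Lk_i|^2$$
for all permutations $\sigma$ and all $k_i\in\Z^d$. These constraints are affine in $z$, so the set is convex. The variable $V=\max\{|Z_i|:X_i\in B(0,3s)\}$ is a seminorm of $(Z_i)$. By Borell's lemma \cite{Bor}, for $M\geq1$, the inequality $\p(V\leq s/M\mid X)\geq2/3$ implies $\p(V\geq s\mid X)\leq Ce^{-cM}$. The first inequality fails with probability at most $3\,\p(V>s/M)$.

The same holds given $Y$ for $V'=\max\{|Z_i|:Y_{\pi(i)}\in B(0,3s)\}$. On the event defining $p(s)$, both $V$ and $V'$ are at least $s$. Since $X$ and $Y$ are independent,
$$p(s)\leq9\,\p(V>s/M)^2+Ce^{-cM}\leq C\Big(M^d\sum_{j\geq0}p(2^js/M)\Big)^2+Ce^{-cM}.$$
Take $M=s^{1/(4d)}$. If $p(s)=O(s^{-a})$ with $a\geq2$, it follows that $p(s)=O(s^{-3a/2})$. So $p$ decays faster than any power, uniformly in $n$, and a typical edge has bounded moments. By Corollary \ref{dirichlet}, so does $Z(0)$.

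The pairs $(x_\alpha,y)$ with $y\in C_\alpha$ also satisfy (\ref{monotone}). Markov's inequality for $\int|Z|^q$ then shows that (a) fails for $B(0,s)$ with probability at most $C_q\sum_\ell(s+\ell)^d\ell^{-q-d}$, the sum being over dyadic $\ell\geq s^{1/4}/2$. Property (b) follows from Poisson tail bounds when $s\leq L$, and from $N\leq2n$ when $s>L$. The number of indices in (c) is dominated by a Poisson variable with bounded mean. These estimates are insensitive to constant factors in the thresholds, so a union bound over dyadic $s$ proves Point 1.\\

\noindent{\bf (II) Linearization.} The map $T$ sends Lebesgue measure to $\mu/\bar E$. Expanding $\psi(y+Z(y))$ to second order for smooth periodic $\psi$ gives
$$-\Delta\varphi=\mu/\bar E-1-\nabla^2:\Theta_0.$$
Here $\Theta_0$ spreads the mass $\frac12Z\otimes Z\,dy$ along $[y,T(y)]$, so $|\Theta_0(B(x,1))|$ is bounded by a power of $\rho(x)$. By (\ref{measure}) and the bound $\E[(1-1/\bar E)^2\|\Delta^{-1}P\mu\|^2]\leq C\Lambda_n/n$, we get
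$$\E\|P\varphi-(-\Delta)^{-1}P\mu\|^2\leq Cn.$$
This is Point 2. The frequencies $|\xi|>1$ contribute at most $\|Z\|^2$ to $\|\varphi\|^2$. Hence, by stationarity, we also have
\begin{equation}\label{sublinear}
\E|\varphi(y)-\varphi(0)|^2\leq C+\frac Cn\sum_{\xi\in\cK}\frac{\min(1,|\xi||y|)^2}{|\xi|^4}\leq C(1+|y|).
\end{equation}

\noindent{\bf (III) The local limit.} Call a random Laguerre tessellation of $\R^d$ {\sl admissible} if it is jointly stationary with $\eta$, its sites and volumes are the points and marks of $\eta$, all moments of $Z(0)$ are finite, and $\E|\varphi(y)-\varphi(0)|^2=O(1+|y|)$. By (I), the weights $u_\alpha-\varphi(0)$ are tight. By (I) and (\ref{sublinear}), each of their subsequential limits in law, taken jointly with $\eta$, is admissible.

Take two admissible tessellations that are independent given $\eta$, normalized by $\varphi(0)=\varphi'(0)=0$. Let $f=u-u'$, a function of the sites. Then
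$$f(Ty)-f(T'y)=\Big(\varphi(y)-u(T'y)+\tfrac12|Z'(y)|^2\Big)+\Big(\varphi'(y)-u'(Ty)+\tfrac12|Z(y)|^2\Big).$$
Both brackets are stationary and non-negative, and for a.e.\ $y$ they vanish only if $Ty=T'y$. They have finite moments, because the proof of (a) applies to admissible tessellations. Since $f(Ty)$ is the sum of $(\varphi-\varphi')(y)$ and the second bracket, $\E f(Ty)^2\leq C(1+|y|)$. The same holds for $T'$.

Let $\vartheta\geq0$ be smooth, non-zero and compactly supported. As $T$ and $T'$ send Lebesgue measure to the same measure,
\begin{align*}
\int\vartheta\Big(\frac yM\Big)\big(f(Ty)-f(T'y)\big)dy
&=\int\Big(\vartheta\Big(\frac yM\Big)-\vartheta\Big(\frac{Ty}M\Big)\Big)f(Ty)\,dy\\
&\quad-\int\Big(\vartheta\Big(\frac yM\Big)-\vartheta\Big(\frac{T'y}M\Big)\Big)f(T'y)\,dy.
\end{align*}
The right-hand side has mean $O(M^{d-1/2})$, while the left-hand side has mean $M^d\,\E[f(T0)-f(T'0)]\int\vartheta$. Hence $T=T'$ a.e. The admissible tessellation is therefore unique and a function of $\eta$, and the convergence holds in probability. Admissibility is preserved by isometries, so uniqueness also gives the equivariance in Point 3.\hfill$\square$

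\end{document}
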